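\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{Definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\dvec}{\boldsymbol d}
\newcommand{\bvec}{\boldsymbol b}
\newcommand{\pvec}{\boldsymbol p}
\newcommand{\qvec}{\boldsymbol q}
\newcommand{\rng}{\operatorname{rng}}
\newcommand{\E}{\operatorname{\mathbb E}}
\renewcommand{\Pr}{\operatorname{\mathbb P}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal sandwiches for random graphs with near-regular degrees}
\author{Claude}
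\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kim and Vu conjectured that a random $d$-regular graph with $d\gg\log n$ can be sandwiched between two binomial random graphs of asymptotically the same density. Gao, Isaev and McKay extended the conjecture to near-regular degree sequences and proved it for dense ones. Behague, Il'kovi\v c and Montgomery proved the regular case.

In this paper we determine, for every near-regular degree sequence, how far the two binomial densities must be from the density of the middle graph. The answer is sharp up to a factor $1+o(1)$ in this distance. For regular graphs it is dictated by the extreme degrees of the binomial graphs. For near-regular graphs there are further obstructions, and we identify all of them. We also find the sharp exponent of the least possible failure probability of a sandwich for regular graphs. The proofs rely on an exposure process that completes a vertex as soon as its degree starts to deviate, and on a sharp coupling for a single neighbourhood.
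\end{abstract}

\section{Introduction}

The binomial random graph $\G(n,p)$ has independent edges, and this makes it comparatively easy to study. The uniformly random graph $\G(n,\dvec)$ with degree sequence $\dvec=(d_1,\dots,d_n)$ has no such independence. One way to transfer results from the first model to the second is to construct a coupling in which, asymptotically almost surely (a.a.s.),
\begin{equation}\label{eq:sandwich}
\G(n,p_1)\subseteq\G(n,\dvec)\subseteq\G(n,p_2).
\end{equation}
Kim and Vu~\cite{KV} conjectured that for $d$-regular graphs with $d\gg\log n$ this is possible with $p_1,p_2\sim d/n$. Gao, Isaev and McKay~\cite{GIM} proposed an extension. Write $\Delta$ for the largest entry of $\dvec$, and $\rng(\dvec)$ for the largest entry minus the smallest.

\begin{Definition}
A sequence $\dvec=\dvec(n)$ is near-regular if $\rng(\dvec)=o(\min\{\Delta,n-\Delta\})$.
\end{Definition}

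\begin{conjecture}[{\cite[Conjecture 1.4]{GIM}}]\label{con:GIM}
If $\dvec$ is near-regular and $\Delta\gg\log n$, then \eqref{eq:sandwich} holds a.a.s.\ in some coupling with $p_1,p_2\sim\Delta/n$.
\end{conjecture}

The closer $p_1$ and $p_2$ are, the more a sandwich says. We prove Conjecture~\ref{con:GIM} and find how close they can be. Our results cover all near-regular sequences, including those with $\Delta=O(\log n)$.

\subsection{Discussion of the previous work}

For regular graphs, the lower containment was proved by Kim and Vu~\cite{KV} for $\log n\ll d\ll n^{1/3}/\log^2n$, and by Dudek, Frieze, Ruci\'nski and \v Sileikis~\cite{DFRS} for $\log n\ll d\ll n$. The first two-sided result is \cite[Theorem~1.5]{GIM}. It proves Conjecture~\ref{con:GIM} for $\Delta=\Omega(n)$, and for $\Delta\gg n/\sqrt{\log n}$ if $\rng(\dvec)=O(\Delta/\log n)$. For sparser sequences it needs $p_2\gg\Delta/n$.

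Klimo\v sov\'a, Reiher, Ruci\'nski and \v Sileikis~\cite{KRRS} treated regular graphs with $\min\{d,n-d\}\gg(n\log n)^{3/4}$. Gao, Isaev and McKay~\cite{GIM2} reached $\min\{\Delta,n-\Delta\}\gg\log^4n$, provided that $\rng(\dvec)\ll\min\{\Delta,n-\Delta\}/\log n$. Behague, Il'kovi\v c and Montgomery~\cite{BIM} then proved the Kim--Vu conjecture in full. Further couplings for small degrees are given in~\cite{GIP}, and lower containments for irregular sequences in~\cite{GO}.

The paper~\cite{BIM} leaves Conjecture~\ref{con:GIM} open, and asks how close $p_1$ and $p_2$ can be. Its authors expect a sandwich for the $d$-regular graph to exist whenever $\G(n,p_1)$ a.a.s.\ has maximum degree at most $d$ and $\G(n,p_2)$ a.a.s.\ has minimum degree at least $d$. We confirm this up to a factor $1+o(1)$ in $|p_i-d/n|$. We also show that the corresponding statement for near-regular sequences is false.

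\subsection{Sharp sandwich theorems}

Throughout, $\dvec$ is a graphical near-regular sequence with $d_1\ge\dots\ge d_n$, other than that of the empty or the complete graph. Put
\[
d=\frac1n\sum_vd_v,\qquad \lambda=\frac d{n-1},\qquad \sigma^2=\lambda(1-\lambda)n,\qquad b_v=d_v-d .
\]
Near-regularity says that $\rng(\dvec)=o(\sigma^2)$. Asymptotics refer to $n\to\infty$, and $a\ll b$ means $a=o(b)$. An edge probability outside $[0,1]$ is rounded to $0$ or $1$. One random graph \emph{embeds} in another if, in some coupling, the first is a.a.s.\ a subgraph of the second.

\begin{Definition}
A positive sequence $x=x(n)$ is an upper gap for $\dvec$ if $\G(n,\dvec)$ embeds in $\G(n,p)$ for some $p=\lambda+(1+o(1))x/n$. It is a lower gap if $\G(n,p)$ embeds in $\G(n,\dvec)$ for some $p=\lambda-(1+o(1))x/n$.
\end{Definition}

As in~\cite{GIM}, two embeddings combine into a sandwich: sample the middle graph first, and then each outer graph from its conditional law. The lower gaps of $\dvec$ are the upper gaps of the complementary sequence.

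For $f,g\in\mathbb R^n$ let $\ip fg=\frac1n\sum_vf_vg_v$ and $\|f\|=\ip ff^{1/2}$. A \emph{weight} is a nonnegative vector $\phi$ with $\ip\phi\one=1$. Define
\[
\kappa(\phi)=\|\phi\|-\|\phi-\one\|=\frac1{\|\phi\|+\sqrt{\|\phi\|^2-1}}\in(0,1],
\]
and, for $K\ge1$,
\[
\Gamma_K=\max_{k,\phi}\Bigl\{b_k+\ip\phi\bvec+\kappa(\phi)\,\sigma\sqrt{2\log k}\Bigr\},
\]
where $k\in[n]$ and $\phi$ ranges over the weights with all entries at most $K$.

\begin{theorem}\label{thm:main}
Suppose that $\sigma^2\gg\log n$ and $0<x\ll\sigma^2$. Then $x$ is an upper gap for $\dvec$ if and only if both of the following hold.
\begin{itemize}
\item[\rm(V)] For every fixed $K$, we have $\Gamma_K\le(1+o(1))x$.
\item[\rm(E)] For every fixed $\eps>0$, only $o(n\sigma^2/x^2)$ pairs $uv$ satisfy $b_u+b_v\ge(1+\eps)x$.
\end{itemize}
In particular, if $\dvec$ is regular, the optimal densities in \eqref{eq:sandwich} are
\[
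p_1,p_2=\lambda\mp(1+o(1))\sqrt{2\lambda(1-\lambda)\log n/n}.
\]
\end{theorem}

\begin{remark}
With $\phi=\one$, condition (V) only asks that the degrees of $\G(n,p)$ exceed $\dvec$. Other weights can matter. Let $r=\sigma\sqrt{2\log n}$, fix $a>0$, and let $b_v\sim ar$ for half of the vertices and $b_v\sim-ar$ for the others. The best weights equal $1+y$ on the first half and $1-y$ on the second, with $0\le y\le1$. Since $ay+\sqrt{1+y^2}-y$ is convex in $y$, the least upper gap is
\[
\max\{1+a,\ 2a+\sqrt2-1\}\,r .
\]
A comparison of degrees requires only $(1+a)r$, and a comparison of edge probabilities requires only $2ar$. For $a>2-\sqrt2$ the truth exceeds both.
\end{remark}

Up to complementation, the remaining sequences have $d=O(\log n)$. Let $\mu_-<d<\mu_+$ be the solutions of
\[
\mu-d-d\log(\mu/d)=\log n .
\]

\begin{theorem}\label{thm:small}
Suppose that $d=O(\log n)$. Then $x$ is an upper gap if and only if $x\ge(1-o(1))(\mu_+-d)$, and a lower gap if and only if $x\ge(1-o(1))(d-\mu_-)$.
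\end{theorem}

For $d=o(\log n)$ the optimal $p_2$ is therefore $(1+o(1))\log n/n$. Theorem~1.5 of~\cite{GIM} gives $n^{-1+\eps}$ here, or about $\log^3n/n$ under a stronger condition on $\rng(\dvec)$.

\begin{corollary}
Conjecture~\ref{con:GIM} is true.
\end{corollary}

Indeed, if $\sigma^2\gg\log n$, then $x=3\rng(\dvec)+\sigma\sqrt{2\log n}$ satisfies (V) and (E) for $\dvec$ and its complement. If $n-d=O(\log n)$, apply Theorem~\ref{thm:small} to the complement.

Our last result concerns the probability of failure. For a relative gap of order $\xi$, the bound in \cite[Theorem~4.1(a,b)]{GIM} is $e^{-\Omega(\xi^3\Delta)}$. The true exponent is quadratic in the gap.

\begin{theorem}\label{thm:prob}
Fix $c>0$. Suppose that $(1+c)\sigma\sqrt{2\log n}\le x\ll\sigma^2$ and $\rng(\dvec)=o(x)$. Let $p_1=\lambda-x/n$ and $p_2=\lambda+x/n$. The minimum over all couplings of the probability that \eqref{eq:sandwich} fails is
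\[
n\exp\Bigl(-(1+o(1))\frac{x^2}{2\sigma^2}\Bigr).
\]
\end{theorem}

We do not examine the gaps on a finer scale than $1+o(1)$. In particular, we do not address the hitting-time conjecture of~\cite{BIM}.

\section{From embedding to sandwiching}

\subsection{The embedding theorem}

For a symmetric matrix $\qvec$, let $\G(n,\qvec)$ contain each pair $uv$ independently with probability $q_{uv}$. As in~\cite{BH,GIM}, we compare $\G(n,\dvec)$ with the $\beta$-model that has expected degrees $\dvec$.

\begin{lemma}\label{l:beta}
There are $z_v>0$ such that the numbers $p_{uv}=z_uz_v/(1+z_uz_v)$, for $u,v\in[n]$, satisfy $\sum_{v\ne u}p_{uv}=d_u$ and $p_{uv}=\lambda+O(\rng(\dvec)/n)$. Uniformly over vertices $u$ and weights $\phi$,
\begin{equation}\label{eq:beta}
\sum_v\phi_vp_{uv}=\lambda n+y+o(|y|+b_1),\qquad\text{where } y=b_u+\ip\phi\bvec .
\end{equation}
\end{lemma}

\begin{proof}
Write $z_v=e^{\beta_v}\sqrt{\lambda/(1-\lambda)}$. For bounded $\beta$,
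\[
n(p_{uv}-\lambda)=\sigma^2\bigl(\beta_u+\beta_v+O(\beta_u^2+\beta_v^2)\bigr).
\]
The linear part of the $u$th degree equation is $\frac{n-2}n\beta_u+\ip\beta\one=b_u/\sigma^2$. Inverting it and using $\sum b_v=0$ puts the equations in the form
\[
\beta_u=\frac n{n-2}\,\frac{b_u}{\sigma^2}+O(\beta_u^2+\|\beta\|^2).
\]
The right side maps the cube $\|\beta\|_\infty\le2\rng(\dvec)/\sigma^2=o(1)$ continuously into itself, so there is a solution in this cube. Summing absolute values gives $\sigma^2\sum|\beta_v|=O(\sum|b_v|)=O(nb_1)$. Hence $\sigma^2\beta_u=b_u+o(|b_u|+b_1)$. Now \eqref{eq:beta} follows, because $|b_v|\le2b_1-b_v$.
\end{proof}

Fix this matrix $\pvec$. A weight supported on one vertex $v$ turns \eqref{eq:beta} into an estimate for $np_{uv}$, with $y=b_u+b_v$.

\begin{theorem}[The embedding theorem]\label{thm:embed}
Fix $0<\delta\le1/10$.
\begin{itemize}
\item[\rm(a)] \underline{Large degrees.} Let $\log n\le L\ll\sigma^2$ and $r=\sigma\sqrt{2L}$. Let $\rho$ be a symmetric nonnegative matrix with rows $\rho_u$, and let $\alpha_u\in[0,1]$ satisfy
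\begin{equation}\label{eq:cond}
\ip\phi{\rho_u}\ge\alpha_u\kappa(\phi)+5\delta\qquad\text{for all vertices $u$ and weights $\phi$.}
\end{equation}
For large $n$ there is a coupling in which
\[
\G(n,\pvec-\rho r/n)\subseteq\G(n,\dvec)\subseteq\G(n,\pvec+\rho r/n)
\]
fails with probability at most $e^{-\delta^2L/2}\sum_ue^{-\alpha_u^2L}$.
\item[\rm(b)] \underline{Small degrees.} If $d=O(\log n)$, then $\G(n,\dvec)$ embeds in $\G(n,(1+\delta)\mu_+/n)$. If $d=\Theta(\log n)$, then $\G(n,(1-\delta)\mu_-/n)$ embeds in $\G(n,\dvec)$.
\end{itemize}
\end{theorem}

\subsection{The coupling procedure and proof techniques}

We expose the edges of $G\sim\G(n,\dvec)$ in random order and build the binomial graph alongside, following~\cite{KV,DFRS,GIM}. A vertex whose edges arrive late needs more than its share of binomial edges. If two such vertices stay in the process, their demands on the pair joining them add up, and the sharp constant is lost.

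We therefore \emph{close} a vertex while its deviation is still negligible, by exposing all its remaining edges at once. Few vertices are closed, and each pair serves at most one of them. This reduces the problem to coupling one neighbourhood with a binomial random set, which is where \eqref{eq:cond} is used. Section~\ref{s:samples} does this by writing the law of the neighbourhood as a mixture of tilted laws. The likelihood-ratio calculation there is of the kind used in the detection of sparse mixtures~\cite{DJ}.

The last edges are covered by a deletion process, as in the two-round scheme of~\cite{GIM2}. Its analysis, and that of a neighbourhood, use switchings~\cite{McKay} along long alternating paths~\cite{GIM,GIM2}. We also use two ideas from~\cite{BIM}: path counts are needed only for most factors, and they can be computed after planting the factor in a random host. The switchings are in Section~\ref{s:switch}.

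We write $G(u)$ for the neighbourhood of $u$ in $G$, and we pass to subsequences freely. Estimates are uniform over all choices for which their hypotheses hold uniformly.

\section{Proofs of the sandwich theorems}

The lower bounds compare weighted degrees in the two models. The following lemma is proved in Section~\ref{s:samples}.

\begin{lemma}\label{l:tail}
Let $\sigma^2\gg\log n$, let $k\in[n]$, and let $\phi$ be a weight with bounded entries. A.a.s.\ $G\sim\G(n,\dvec)$ satisfies, for all $u\le k$,
\[
\sum_{v\in G(u)}\phi_v\ge\sum_v\phi_vp_{uv}-\|\phi-\one\|\,\sigma\sqrt{2\log k}-o(\sigma\sqrt{\log n}).
\]
\end{lemma}

For comparison, let $H\sim\G(n,p)$ with $p=\lambda+o(\sigma^2/n)$, and let $U$ be a set of at most $n/\log^2n$ vertices. By Bernstein's inequality, a.a.s.\ the sums $\sum_{v\in H(u)\cap U}\phi_v$, for $u\in U$, are all within $o(\sigma\sqrt{\log n})$ of their means. The sums $X_u=\sum_{v\in H(u)\setminus U}\phi_v$ are independent of these and of each other. Each is a sum of independent bounded variables with total variance $(1+o(1))\|\phi\|^2\sigma^2$. Kolmogorov's exponential bounds~\cite[Chapter~X]{Petrov} give
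\begin{equation}\label{eq:moderate}
\Pr\bigl(X_u\le\E X_u-y\|\phi\|\sigma\bigr)=e^{-(1+o(1))y^2/2}\qquad(1\ll y\ll\sigma).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $L=\log n$ and $r=\sigma\sqrt{2\log n}$. For $k=\lceil n/\log n\rceil$ we have $b_k\ge-o(b_1)$, since $\sum b_v=0$. Using $\phi=\one$ with this $k$ and with $k=1$ gives
\begin{equation}\label{eq:Gamma}
\Gamma_K\ge(1-o(1))\max\{b_1,r\}.
\end{equation}

\paragraph{Sufficiency.}
Assume (V) and (E), so that $b_1,r\le(1+o(1))x$. It suffices to embed $\G(n,\dvec)$ in $\G(n,p)$ for $p=\lambda+(1+3\delta)x/n$ and every small fixed $\delta$. Put
\[
q_{uv}=\max\{p,\ p_{uv}+\delta x/n\},\qquad \rho_{uv}=\frac nr(q_{uv}-p_{uv}),\qquad \alpha_u=\sqrt{\frac{\log u}{\log n}} .
\]
If $q_{uv}\ne p$, then \eqref{eq:beta} gives $b_u+b_v\ge(1+\delta)x$ and $q_{uv}-p=O(x/n)$. By (E), the Kullback--Leibler divergence of $\G(n,\qvec)$ from $\G(n,p)$ is at most $\sum(q_{uv}-p)^2/(p(1-p))=o(1)$. Their total variation distance is therefore $o(1)$.

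By (V) and \eqref{eq:beta}, for fixed $K$ and large $n$, every weight bounded by $2K$ satisfies $\ip\phi{\rho_u}\ge\alpha_u\kappa(\phi)+\delta$. We claim that every weight satisfies this with $\delta/3$ in place of $\delta$. If $\|\phi\|\ge2/\delta$, the claim holds because $\kappa(\phi)\le\delta/2$ and $\rho_{uv}\ge(1-o(1))\delta$. Otherwise, truncating $\phi$ at $K$ lowers its mean by some $m\le4/(\delta^2K)$. The weight $\phi'=\min\{\phi,K\}/(1-m)$ satisfies
\[
\|\phi'\|\le\|\phi\|/(1-m),\qquad \ip\phi{\rho_u}\ge(1-m)\ip{\phi'}{\rho_u}.
\]
Since $\kappa$ is a decreasing, uniformly continuous function of the norm, the claim follows for $K$ large in terms of $\delta$. Theorem~\ref{thm:embed}(a) now embeds $\G(n,\dvec)$ in $\G(n,\qvec)$, with failure probability $n^{-\Omega(1)}\sum_u1/u=o(1)$.

\paragraph{Necessity of (V).}
Suppose that $G\sim\G(n,\dvec)$ embeds in $H\sim\G(n,p)$, where $p=\lambda+(1+o(1))x/n$. Let $(k,\phi)$ attain $\Gamma_K$. A.a.s.\ some $u\le k$ has
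\[
\sum_{v\in H(u)}\phi_v\le pn-\|\phi\|\,\sigma\sqrt{2\log k}+o(r).
\]
If $\log k=o(\log n)$, this is Chebyshev's inequality for $u=1$. If $\log k=\Omega(\log n)$, it follows from \eqref{eq:moderate} with $U=\{1,\dots,\lfloor k/\log^2n\rfloor\}$.

For $u\le k$, the number $b_u+\ip\phi\bvec$ lies between $\Gamma_K-r$ and $2b_1$, so it is $O(\Gamma_K)$ by \eqref{eq:Gamma}. By Lemma~\ref{l:tail} and \eqref{eq:beta}, a.a.s.\ all $u\le k$ satisfy
\[
\sum_{v\in G(u)}\phi_v\ge\lambda n+b_k+\ip\phi\bvec-\|\phi-\one\|\,\sigma\sqrt{2\log k}-o(\Gamma_K).
\]
Comparing the two displays gives (V).

\paragraph{Necessity of (E).}
Suppose also that (E) fails for some $\eps<1$. Along a subsequence there is a set $F$ of $m=\Theta(n\sigma^2/x^2)$ pairs with $b_u+b_v\ge(1+\eps)x$. By (V) and \eqref{eq:Gamma}, $m=o(n)$. Set $\rho_{uv}=\eps/2$ on $F$ and $\rho_{uv}=2$ elsewhere. Then $\ip\phi{\rho_u}\ge\kappa(\phi)+\eps/4$ for all weights. Indeed, either $\|\phi\|\ge4/\eps$ and $\kappa(\phi)\le\eps/4$, or $\ip\phi{\rho_u}=2-o(1)$ by the Cauchy--Schwarz inequality.

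By Theorem~\ref{thm:embed}(a), $\G(n,\pvec-\rho r/n)$ embeds in $G$, and hence in $H$. Its edge probabilities on $F$ are at least $p'=\lambda+(1+\eps/3)x/n$. So $\Bin(m,p')\le\Bin(m,p)$ a.a.s.\ in some coupling. But the difference of the means and both standard deviations have order $\sigma^2/x\to\infty$. This contradicts the central limit theorem.\qed

\subsection{Proof of Theorem~\ref{thm:small}}

Sufficiency follows from Theorem~\ref{thm:embed}(b). For the lower gap with $d=o(\log n)$, note that $\mu_-=o(d)$, so $p=0$ works.

For necessity, fix $c\in(0,1)$ and let $np=d+(1-c)(\mu_\pm-d)$. By convexity, $np-d-d\log(np/d)\le(1-c)\log n$. For the plus sign, $\G(n,p)$ thus has at least $n^{c-o(1)}$ vertices of degree $d_n-1$ in expectation. For the minus sign, the same holds for degree $d_1+1$. By the usual second moment calculation~\cite[Chapter~3]{Bol}, such a vertex exists a.a.s., and it rules out the containment.\qed

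\subsection{Proof of Theorem~\ref{thm:prob}}

For small fixed $\delta$, apply Theorem~\ref{thm:embed}(a) with $r=x/(1+6\delta)$, $\rho_{uv}=1+5\delta$ and $\alpha_u=1$. Since $p_{uv}=\lambda+o(x/n)$, this gives \eqref{eq:sandwich} with failure probability at most $ne^{-r^2/2\sigma^2}$.

Conversely, every coupling fails when $\G(n,p_2)$ has a vertex of degree less than $d_n$. Apply \eqref{eq:moderate} with $\phi=\one$, $|U|=\lfloor n/\log^2n\rfloor$ and $y=(1+\delta)x/\sigma$. It shows that such a vertex exists with probability at least $ne^{-(1+o(1))y^2/2}$. Let $\delta\to0$.\qed

\section{Proof of Theorem~\ref{thm:embed}}

By complementation we assume from now on that $\lambda\le1/2$. In case (b) we put $L=\log n$ and $r=\sigma\sqrt{2L}$. In both cases $dL\le r^2\le3dL$.

An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $O(e^{-CL})$ for any prescribed constant $C$. Constants in the description of the event may depend on $C$. A \emph{grid} is a subdivision of an interval with mesh $e^{-C'L}$, where $C'$ is a large constant. W.v.h.p.\ no cell of a grid contains two of $n^2$ independent uniform points of $[0,1]$. We may take union bounds over vertices and grid points.

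\subsection{Random neighbourhoods and random factors}\label{s:tools}

Let $I\subseteq[n]$ with $|I|\ge n/3$. A \emph{profile} is a positive vector $\pi=(\pi_v)_{v\in I}$ whose entries are asymptotically equal and at most $1/2+o(1)$. Its odds are $\omega_v=\pi_v/(1-\pi_v)$.

\begin{Definition}
Let $1/n\le\gamma=o(1)$. A random set $N\subseteq I$ of fixed size $D$ is a $(\pi,\gamma)$-sample if $|\sum_v\pi_v-D|\le\gamma D$ and, for all $U\subseteq I$ and $v,w\in I\setminus U$,
\[
\omega_w\Pr(N=U\cup\{v\})\le(1+\gamma)\,\omega_v\Pr(N=U\cup\{w\}).
\]
\end{Definition}

Give the elements of $N$ independent uniform times $T_v\in[0,1]$, and let $N_t=\{v\in N:T_v\le t\}$. We always write $s=1-t$. Put
\begin{equation}\label{eq:M}
\pi_v(t)=\frac{s\pi_v}{1-t\pi_v},\qquad M(t)=|N\setminus N_t|-\sum_{v\in I\setminus N_t}\pi_v(t),\qquad \varsigma^2=\sum_v\pi_v(1-\pi_v).
\end{equation}
The odds of $\pi_v(t)$ are $s\omega_v$. The next three lemmas concern a $(\pi,\gamma)$-sample $N$ of size $D$. They are proved in Section~\ref{s:samples}.

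\begin{lemma}\label{l:conc}
Let $\xi=\max\pi_v/\min\pi_v-1$, and let $c\in\mathbb R^I$ have bounded entries. W.v.h.p., for all $t$,
\begin{itemize}
\item[\rm(a)] $\sum_{v\in N_t}c_v=t\sum_vc_v\pi_v+O(\gamma D+\sqrt{DL})$;
\item[\rm(b)] $|N_t|-tD=O(\sqrt{sDL}+L)$;
\item[\rm(c)] $M(t)=O\bigl(\bigl||N_t|-tD\bigr|+s\gamma D+\xi(\sqrt{sDL}+L)+1\bigr)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:clocks}
Given independent exponential variables $E_v$ of mean $1$, one can realise $N$ as $\{v:E_v\le\Lambda_v\}$, where the random numbers $\Lambda_v$ always satisfy $\max\Lambda_v\le(1+o(1))\min\Lambda_v$.
\end{lemma}

\begin{lemma}\label{l:star}
In case (a) of Theorem~\ref{thm:embed}, suppose that
\begin{equation}\label{eq:H}
\gamma D\ll r\ll D,\qquad \varsigma^2\le(1+o(1))\sigma^2 .
\end{equation}
Fix an integer $J\ge1$ and put $\alpha=J\delta$, $g_j=j\delta$ and $a_j=\alpha-\sqrt{\alpha^2-g_j^2}$. Let $\rho,\psi^0,\dots,\psi^{J-1}\in\mathbb R^I$ have bounded entries, with $\psi^0=0$. Suppose that each $\psi^j$ has mean $o(1)$ and mean square at most $a_j^2+o(1)$ over $I$, and that
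\[
\rho_v+\psi^j_v\ge g_j+2\delta\qquad\text{for all }v,j.
\]
Let $R^\pm$ contain each $v\in I$ independently with probability $\pi_v\pm\rho_vr/|I|$. Then each of $N\subseteq R^+$ and $R^-\subseteq N$ holds in some coupling with probability at least $1-e^{-(\alpha^2-o(1))L}$.
\end{lemma}

Now let $S$ be a graph on $V\subseteq[n]$, where $|V|\sim n$. Let $B$ be a uniformly random spanning subgraph of $S$ with prescribed degrees $D_v\sim D\ge1$; we call such subgraphs \emph{factors}. Let $e_B(X,Y)$ count the ordered pairs in $X\times Y$ that are edges of $B$. A factor is \emph{mixing} if
\[
e_B(X,Y)\ge Dn/20\qquad\text{for all }X,Y\subseteq V\text{ with }|X|,|Y|\ge(0.9-\lambda)n.
\]
If $\lambda\le1/10$, counting degrees shows that every factor is mixing. We call $(S,B)$ \emph{admissible} if the complement of $S-B$ in $V$ has maximum degree at most $\Delta$, and $B$ is mixing with probability at least $1-e^{-2n}$. The next two lemmas are proved in Section~\ref{s:switch}.

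\begin{lemma}\label{l:nbhd}
Let $(S,B)$ be admissible, with $D\to\infty$ and $(\log^2D)/D\le\gamma=o(1)$. Let the numbers $\pi_{vw}=y_vy_w/(1+y_vy_w)$ be asymptotically equal and at most $1/2+o(1)$. Suppose that $|D_v-\sum_{w\in S(v)}\pi_{vw}|\le\gamma D$ for all $v\in V$. Then each $B(u)$ is a $((\pi_{uv})_{v\in S(u)},O(\gamma))$-sample.
\end{lemma}

\begin{lemma}\label{l:cover}
Let $(S,B)$ be admissible, and let $S_q$ keep each edge of $S$ independently with probability $q$. Suppose that $qn\gg D$ and $qn=\Omega(r)$. If $qn\gg L$, then $B\subseteq S_q$ w.v.h.p.\ in some coupling. If $d=O(\log n)$, $L=\log n$ and $qn\ge(1+\Omega(1))\log n$, then $B$ embeds in $S_q$.
\end{lemma}

For $d=o(\log n)$, Theorem~\ref{thm:embed}(b) follows from Lemma~\ref{l:cover} with $S=K_n$. In the rest of this section we therefore assume $d=\Theta(\log n)$ in case (b).

\subsection{Specifying the procedure}

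Choose $\eps=o(1)$ such that $\eps^{10}\ge\rng(\dvec)/d+1/\log\log n$, and in case (a) also $\eps^{10}\ge L/d$. Put
\[
s_1=\eps r/d,\qquad t_1=1-s_1,\qquad \theta(t)=\eps rs^{1/4},\qquad \gamma(t)=\frac{\theta(t)}{sd}=s_1s^{-3/4},\qquad \eta=n^{-\eps^4/6}.
\]
For $t\le t_1$ we have $\theta(t)\ge\eps^{5/4}d^{3/8}L^{5/8}$. Consequently,
\begin{equation}\label{eq:param}
\gamma(t)\le s_1^{1/4}=o(1),\qquad\int_0^1\gamma(t)\,dt=4s_1,\qquad L=O(\eps^{-5/4}\theta(t)),\qquad\log^2d\ll\theta(t).
\end{equation}

Give the edges of $G\sim\G(n,\dvec)$ independent uniform times in $[0,1]$. Let $G_t$ consist of the edges with time at most $t$.

\begin{quote}
\textbf{Procedure.} Let $t$ increase from $0$ to $t_1$, and observe $G_t$. Close a vertex $u$ at the first time $t\le1-\eps^4$, if any, at which
\[
\bigl||G_t(u)|-td_u\bigr|\ge\eps^2r .
\]
To close $u$ is to expose all its edges and their times. If several vertices qualify at once, close them one after another.
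\end{quote}

A \emph{state} is the information exposed at some moment, possibly between two closures at the same time. In a given state, let $W$ be the set of closed vertices and $V=[n]\setminus W$. Let $S$ be the complement of $G_t$ on $V$, and let $B=G\cap S$. The degrees $D_v$ of $B$ are determined by the state. All factors of $S$ with these degrees have the same number of edges, so they give the state the same likelihood. Conditionally on the state, $B$ is therefore a uniform factor, and its times are independent and uniform on $(t,1]$.

Define $p_{uv}(t)$ from $p_{uv}$ as in \eqref{eq:M}. For each $u$, fix a list of $O(1)$ vectors in $\mathbb R^n$ with bounded entries, including $\one$. The other vectors are specified in Section~\ref{s:large}. A state at time $t$ is \emph{good} if:
\begin{itemize}
\item[(i)] $B$ is mixing (with $D=sd$) with conditional probability at least $1-e^{-2n}$;
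\item[(ii)] $|W|\le\eta n$;
\item[(iii)] $\sum_{v\in S(u)}c_v=(1-t\lambda)\sum_vc_v+o(n)$ for all $u\in V$ and all $c$ in the list of $u$;
\item[(iv)] $D_u-\sum_{v\in S(u)}p_{uv}(t)=O(\theta(t))$ for all $u\in V$.
\end{itemize}
Properties (iii) and (iv) give $D_u\sim sd$. By Lemma~\ref{l:nbhd} and \eqref{eq:param}, in a good state
\begin{equation}\label{eq:good}
B(u)\text{ is a }\bigl((p_{uv}(t))_{v\in S(u)},O(\gamma(t))\bigr)\text{-sample for all }u\in V.
\end{equation}
By Lemma~\ref{l:marg} below, each $e\in S$ then lies in $B$ with probability $(1+O(\gamma(t)))p_e(t)$.

\begin{lemma}\label{l:good}
W.v.h.p.\ all states are good.
\end{lemma}

\begin{proof}
\emph{Property (i).} If $\lambda\le1/10$, this follows from the other properties. Otherwise we use the enumeration theorem of Barvinok and Hartigan~\cite{BH}; see also \cite[Theorem~7.1 and Lemma~7.3]{GIM}. For near-regular $\dvec$ with $1/10\le\lambda\le1/2$, it shows that $\G(n,\pvec)$ has degree sequence $\dvec$ with probability $e^{O(n)}(\det Q)^{-1/2}\ge e^{-O(n\log n)}$. Here $Q$ is the covariance matrix of the degrees. Conditioned on this event, $\G(n,\pvec)$ is $\G(n,\dvec)$.

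Give the edges of $\G(n,\pvec)$ uniform times, and let $|X|,|Y|\ge0.4n$. Except with probability $e^{-\Omega(sdn)}$, at least $sdn/10$ pairs in $X\times Y$ are edges with time greater than $t$. Take a union bound over $X$, $Y$ and $s=2^is_1$, and note that $s_1d\ge\sqrt n$. After conditioning on the degrees, we find that $e_{G-G_t}(X,Y)\ge sdn/20$ for all such $X,Y$ and all $t\le t_1$, except with probability $e^{-\Omega(n^{3/2})}$. By Doob's maximal inequality, w.v.h.p.\ the conditional probability of the exception never exceeds $e^{-2n}$.

In particular, for all $\lambda\le1/2$, the pair $(K_n,G)$ is admissible. By Lemma~\ref{l:nbhd},
\begin{equation}\label{eq:initial}
G(u)\text{ is a }\bigl((p_{uv})_{v\ne u},O((\log^2d)/d)\bigr)\text{-sample.}
\end{equation}

\emph{Properties (ii) and (iii).} Condition on $G$. If $u$ is closed, then its edges to smaller vertices, or its edges to larger vertices, show a deviation of at least $\eps^2r/2$. For $m$ uniform times, the Dvoretzky--Kiefer--Wolfowitz inequality~\cite{Massart} bounds the probability of a deviation $y$ at some time by $2e^{-2y^2/m}$. So each of the two events has probability at most $2e^{-\eps^4L/3}$. Events of the same kind are independent for different $u$. Hence $|W|>\eta n$ with probability at most $2(4e^{1-\eps^4L/6})^{\eta n/2}$, which proves (ii). Now (iii) follows from \eqref{eq:initial} and Lemma~\ref{l:conc}(a).

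\emph{Property (iv).} Let $M_u(t)$ be the quantity in \eqref{eq:M} for the sample $G(u)$. The left side of (iv) equals $M_u(t)-\sum_{w\in W}\chi_{uw}(t)$, where
\[
\chi_{uw}(t)=\one\{uw\in G-G_t\}-p_{uw}(t)\one\{uw\notin G_t\}.
\]
Let $u\in V$. If $s\ge\eps^4$, then $||G_t(u)|-td_u|\le\eps^2r+1=O(\theta(t))$. The range $s<\eps^4$ occurs only in case (a), where $sd\ge\eps r\ge L$. There Lemma~\ref{l:conc}(b) bounds the deviation by $O(rs^{1/2})=O(\theta(t))$. By Lemma~\ref{l:conc}(c), with $\xi=O(\eps^{10})$, and by \eqref{eq:param}, w.v.h.p.\ $M_u(t)=O(\theta(t))$ for all $u\in V$ in all states.

Fix $u$ and a grid point $t^*=1-s^*\le t_1$. Consider the successive vertices $w\ne u$ that are closed from a good state at a time $t\le t^*$, while $u\in V$. There are at most $\eta n+1$ of them. If $uw\in G_t$, then $\chi_{uw}(t^*)=0$. Otherwise let $P$ be the conditional probability that $uw\in B$. Conditionally on the state,
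\[
\E\chi_{uw}(t^*)=P\frac{s^*}s-p_{uw}(t^*)\Bigl(1-P+P\frac{s^*}s\Bigr).
\]
This vanishes at $P=p_{uw}(t)$. Since $P=(1+O(\gamma(t)))p_{uw}(t)$, it is $O(\gamma(t^*)s^*\lambda)$. Also $\E\chi_{uw}(t^*)^2=O(s^*\lambda)$.

Let $y=CL/\theta(t^*)=O(\eps^{-5/4})$. The sum over these $w$ of the conditional values of $\log\E e^{\pm y\chi_{uw}(t^*)}$ is at most
\[
O\bigl(y\eta\theta(t^*)+y^2e^y\eta s^*d\bigr)=O(\eta e^y\eps^{-2}L)=o(L).
\]
The maximal inequality for exponential supermartingales shows that all partial sums of the $\chi_{uw}(t^*)$ have absolute value at most $\theta(t^*)$, except with probability $e^{-(C-o(1))L}$. Moving from a time $t$ to the next grid point changes such a sum by $O(1)$. Thus, w.v.h.p., a state satisfies (iv) whenever all earlier closures were made from good states. The constant obtained does not depend on the constant assumed in (iv). Induction on the number of closures completes the proof.
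\end{proof}

\subsection{Constructing the binomial graph}

We treat the two containments separately. Let $\G(n,\qvec)$ be the upper or the lower graph in the theorem. We build $H\sim\G(n,\qvec)$ using only exposed information and fresh randomness, so the conditional law of $B$ is unaffected.

Call a pair \emph{open} if both its ends are in $V$. In a good state, a pair $e\in S$ enters $G_t$ at rate $\Pr(e\in B)/s$. For a suitable constant $C$, this rate lies between
\[
h_e^\pm(t)=(1\pm C\gamma(t))\frac{p_e}{1-tp_e}.
\]
For the upper graph, put an open pair in $H$ when it enters $G_t$. Add extra arrivals so that each open pair outside $H$ enters $H$ at rate exactly $h_e^+(t)$.

For the lower graph, thin the arrivals of $G_t$ so that each $e\in S$ enters $H$ at rate exactly $h_e^-(t)$. Open pairs in $G_t-H$ enter independently at the same rate. Redefine $h_e^-$ to be zero from the time its integral reaches $-\log(1-q_e)$.

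When an end of an open pair $e$ is closed at time $t$, or when $t=t_1$, give $e$ a final trial. The trial puts $e$ in $H$ with probability
\[
q_e(t)=1-(1-q_e)\exp\int_0^th_e^\pm .
\]
By \eqref{eq:param},
\begin{equation}\label{eq:top}
q_e(t)=\max\Bigl\{0,\ p_e(t)+\frac{q_e-p_e}{1-tp_e}+O(\eps r/n)\Bigr\}.
\end{equation}
For the upper graph $q_e-p_e=\Omega(r/n)$, so $q_e(t)$ is indeed positive. The trials made at one step are mutually independent given the past, but we may couple them with the edges exposed at that step. If a state is not good, we finish $H$ independently of $G$.

The graph $H$ has the required law. To see this, give a pair the value $0$ if it is in $H$. Otherwise give it the value $1-q_e(t)$ before its trial and $1$ afterwards. For any set $F$ of pairs, the product of the values over $F$ is a bounded martingale. Hence $\Pr(H\cap F=\emptyset)=\prod_{e\in F}(1-q_e)$.

By Lemma~\ref{l:good}, two tasks remain. When $u$ is closed from a good state, we must couple $N=B(u)$ with the set $R\subseteq S(u)$ of successful trials. At time $t_1$, we must couple $B$ with the successful trials on $S$.

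\subsection{Large degrees}\label{s:large}

We first construct the vectors for Lemma~\ref{l:star}. Fix $u$, and let $\alpha=J\delta$ be the least multiple of $\delta$ that is at least $\alpha_u+\delta$. By \eqref{eq:cond}, $\ip\phi{\rho_u}\ge\alpha\kappa(\phi)+3\delta$ for every weight. Let $\psi$ range over the vectors of mean zero with $\|\psi\|\le a_j$. The minimax theorem gives
\begin{align*}
\max_\psi\min_v(\rho_{uv}+\psi_v)
&=\min_\phi\bigl(\ip\phi{\rho_u}+a_j\|\phi-\one\|\bigr)\\
&\ge3\delta+\min_\phi\Bigl(\alpha\|\phi\|-\sqrt{\alpha^2-g_j^2}\,\|\phi-\one\|\Bigr)\ \ge\ 3\delta+g_j .
\end{align*}
The last step is the Cauchy--Schwarz inequality, since $\|\phi\|^2=1+\|\phi-\one\|^2$.

Truncate an optimal $\psi$ to $[-8/\delta,8/\delta]$. This preserves $\rho_{uv}+\psi_v\ge g_j+3\delta$ and moves the mean by at most $\delta/2$. Subtract the mean. The result is a bounded vector $\psi^j$ of mean zero, with $\|\psi^j\|\le a_j$ and $\rho_{uv}+\psi^j_v\ge g_j+5\delta/2$. These inequalities survive if all entries of $\rho$ are capped at $16/\delta$, which only strengthens the conclusion of the theorem. So we take $\rho$ bounded. Put each $\psi^j$ and its coordinatewise square in the list of $u$.

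Suppose that $u$ is closed from a good state at time $t$, and let $I=S(u)$. Then $D_u\sim sd\ge\eps^4d\gg r$ and $\gamma(t)D_u=O(\eps r)$. Also $|I|\sim(1-t\lambda)n$, so
\[
\varsigma^2\sim\frac{s}{1-t\lambda}\,\sigma^2\le\sigma^2.
\]
Thus the sample \eqref{eq:good} satisfies \eqref{eq:H}. By (iii), restricting $\psi^j$ to $I$ changes its mean and mean square by $o(1)$. By \eqref{eq:top}, the trial probabilities are $p_{uv}(t)\pm(\rho_{uv}+o(1))r/|I|$. Lemma~\ref{l:star} gives the required containment with failure probability at most $e^{-(\alpha_u^2+\delta^2-o(1))L}$.

Finally, \eqref{eq:cond} implies $\rho_{uv}\ge5\delta$. For the lower graph, all trial probabilities at time $t_1$ are therefore zero. For the upper graph they exceed $\delta r/n$, while $D=\eps r$, so Lemma~\ref{l:cover} applies. Summing the failure probabilities proves part (a).

\subsection{Small degrees}

Let $\mu=nq_e$, which is $(1+\delta)\mu_+$ or $(1-\delta)\mu_-$, and put $x=\mu-d$. Suppose that $u$ is closed from a good state, with remaining degree $D=sd+o(\log n)$. Represent $N$ as in Lemma~\ref{l:clocks}, and let $R=\{v:E_v\le c_v\}$, where $1-e^{-c_v}=q_{uv}(t)$.

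Consider the upper graph. If $N\not\subseteq R$, then some $\Lambda_v$ exceeds $c_v$. Hence at most $D$ of the $E_w$ lie below $(1-o(1))\min c_v$. By \eqref{eq:top}, their number is binomial with mean $D+x'$, where $x'=x+o(\log n)>0$.

For the lower graph there is nothing to prove if all $c_v$ vanish. Otherwise $R\not\subseteq N$ implies that at least $D$ of the $E_w$ lie below $(1+o(1))\max c_v$. Their number has mean $D+x'$, where $x'=x+o(\log n)<0$.

In both cases Chernoff's bound on the failure probability is $e^{-\Psi(D,x')}$, where
\[
\Psi(D,x')=x'-D\log(1+x'/D).
\]
This function decreases in $D$, and $D\le\Delta\sim d$. Since $\Psi(d,\mu_\pm-d)=\log n$, we obtain $\Psi(D,x')\ge(1+\Omega(1))\log n$. So a.a.s.\ no closure fails.

At time $t_1$ the lower trial probabilities are zero. The upper ones are at least $(1+\delta/2)\log n/n$, because $\mu_+-d\ge\log n$. As $\eps r=o(\log n)$, Lemma~\ref{l:cover} completes the proof of part (b).\qed

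\section{Coupling one neighbourhood}\label{s:samples}

Throughout this section, $N$ is a $(\pi,\gamma)$-sample of size $D$.

\subsection{Marginals and concentration}

For $U\subseteq I$ with $|U|\le D$, put $\pi^U_v=y\omega_v/(1+y\omega_v)$ for all $v\in I$, where $y\ge0$ is determined by $\sum_{v\notin U}\pi_v^U=D-|U|$.

\begin{lemma}\label{l:marg}
For $v\notin U$ we have $\Pr(v\in N\mid U\subseteq N)=(1+O(\gamma))\pi_v^U$. In particular, $\Pr(v\in N)=(1+O(\gamma))\pi_v$.
\end{lemma}

\begin{proof}
Assume $|U|<D$. For a set $A\supseteq U$ of size $D$, put
\[
m(A)=\sum_{w\notin A}\pi_w^U=\sum_{w\in A\setminus U}(1-\pi^U_w)=\Theta(D-|U|).
\]
Let $v\in A$ and $w\notin A$, and let $A'$ be obtained from $A$ by replacing $v$ with $w$. Then $m(A')=(1+O(1/n))m(A)$, so
\[
\Pr(N=A)\frac{(1-\pi_v^U)\pi_w^U}{m(A)}=(1+O(\gamma))\Pr(N=A')\frac{\pi_v^U(1-\pi_w^U)}{m(A')} .
\]
Summing over $(A,w)$ shows that the conditional odds of $v\in N$ are $(1+O(\gamma))y\omega_v$. If $U=\emptyset$, then $y=1+O(\gamma)$.
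\end{proof}

Let $f\in\mathbb R^I$ with $\|f\|_\infty=o(1)$, and write $f(N)=\sum_{v\in N}f_v$. Let $\bar f$ and $\operatorname{var}f$ be the mean and variance of its entries. \emph{Tilting by $f$} means reweighting the law of $N$ by $e^{f(N)}$. The result is a $(\pi',\gamma)$-sample, where $\pi'$ has odds proportional to $\omega_ve^{f_v}$ and the same sum as $\pi$. Taylor expansion gives
\begin{equation}\label{eq:tilt}
\pi'_v=\pi_v+\frac{\varsigma^2}{|I|}\bigl(f_v-\bar f+o(\|f\|_\infty)\bigr).
\end{equation}
The derivative of $\log\E e^{yf(N)}$ in $y$ is the mean of $f(N)$ after tilting by $yf$. Integrating over $0\le y\le1$, with Lemma~\ref{l:marg} and \eqref{eq:tilt}, gives
\begin{equation}\label{eq:mgf}
\log\E e^{f(N)}=\sum_vf_v\pi_v+\tfrac12\varsigma^2\operatorname{var}f+O(\gamma D\|f\|_\infty)+o(D\|f\|_\infty^2).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:tail}]
We bound both tails, so complementation allows us to assume $\lambda\le1/2$. Fix $c>0$, and let $a=\|\phi-\one\|+c$ and $y=\sqrt{2\log k}+c\sqrt{\log n}$. Apply \eqref{eq:mgf} to the sample \eqref{eq:initial}, with $f=\pm y\phi/(a\sigma)$. By Markov's inequality, a deviation of $ay\sigma$ has probability at most $e^{-y^2/2+o(\log n)}=o(1/k)$. Take a union bound and let $c\to0$.
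\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:conc}]
Part (a) is trivial if $D=O(L)$. If $D\gg L$, its case $t=1$ follows from \eqref{eq:mgf} with $f=\pm c\sqrt{L/D}$. Its other cases, and part (b), follow from Bernstein's inequality conditionally on $N$, applied on a grid. For (c), use the identity
\[
M(t)=\sum_{v\in N}\frac{1-\pi_v}{1-t\pi_v}\bigl(\one\{T_v>t\}-s\bigr)+s\sum_{v\in I}\frac{\one\{v\in N\}-\pi_v}{1-t\pi_v}.
\]
In each sum the coefficients equal a common bounded value plus $O(\xi)$. The common values contribute $O(||N_t|-tD|+s\gamma D)$. At grid points the remainders contribute $O(\xi(\sqrt{sDL}+L+s\gamma D))$, by Bernstein's inequality and part (a). Passing to other times costs $O(1)$.
\end{proof}

\subsection{Comparing two samples}

\begin{proof}[Proof of Lemma~\ref{l:clocks}]
The process $N_t$ is a Markov chain. When $N_t=U$, an element $v\notin U$ arrives at rate $\Pr(v\in N\mid U\subseteq N)/s$. We use the standard construction of such a chain, in which $v$ arrives when the integral of its rate reaches $E_v$. After $v$ has arrived, define its rate to be $\pi_v^{N_t}/s$. Let $\Lambda_v$ be the integral of the rate over $[0,1]$. Then $N=\{v:E_v\le\Lambda_v\}$, and Lemma~\ref{l:marg} gives
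\begin{equation}\label{eq:Lambda}
\Lambda_v=(1+O(\gamma))\int_0^1\pi_v^{N_t}\,\frac{dt}s .
\end{equation}
The integrands for different $v$ agree up to a factor $1+o(1)$.
\end{proof}

\begin{lemma}\label{l:compare}
In case (a) of Theorem~\ref{thm:embed}, assume \eqref{eq:H}. Let $N'\subseteq I$ be a $(\pi',\gamma)$-sample of size $D'\sim D$, with $\pi'_v\ge\pi_v+\Omega(r/n)$ for all $v$. Then $N\subseteq N'$ w.v.h.p.\ in some coupling.
\end{lemma}

\begin{proof}
Realise $N$ and $N'$ with the same variables $E_v$. We first show that w.v.h.p.
\begin{equation}\label{eq:int}
\int_0^1|M(t)|\,\frac{dt}s=O(r).
\end{equation}
Let $s_0=L/D$. For $s\ge s_0$, Lemma~\ref{l:conc} gives $M(t)=O(\sqrt{sDL}+s\gamma D)$, which contributes $O(r)$. For $s<s_0$, use $|M(t)|\le|N\setminus N_t|+O(sD)$. This contributes $O(L)+Z$, where $Z=\sum_{v\in N}\max\{0,\log(s_0/(1-T_v))\}$. Since $\E e^{Z/2}=(1+s_0)^D\le e^L$ and $L\ll r$, \eqref{eq:int} follows.

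With $y$ as in the definition of $\pi^{N_t}$,
\[
\pi_v^{N_t}-\pi_v(t)=\frac{(y-s)\omega_v}{(1+y\omega_v)(1+s\omega_v)} .
\]
These numbers are asymptotically equal, and their sum over $v\notin N_t$ is $M(t)$. So each is $(1+o(1))M(t)/|I\setminus N_t|$. By \eqref{eq:Lambda} and \eqref{eq:int}, the numbers $\Lambda_v+\log(1-\pi_v)$ are $O(r/n)$ and agree up to $o(r/n)$. In terms of the uniform variables $X_v=1-e^{-E_v}$, we obtain w.v.h.p.
\[
N=\{v:X_v\le\pi_v+\vartheta+o(r/n)\},\qquad N'=\{v:X_v\le\pi_v'+\vartheta'+o(r/n)\},
\]
for some random $\vartheta,\vartheta'=O(r/n)$ that do not depend on $v$.

For deterministic $a,a'=O(r/n)$, the sum
\[
\sum_v\bigl(\one\{X_v\le\pi'_v+a'\}-\one\{X_v\le\pi_v+a\}\bigr)
\]
has variance $o(D)$. By Bernstein's inequality it is w.v.h.p.\ within $o(r)$ of its mean. Rounding $a,a'$ to multiples of $1/n$ makes this uniform in $a,a'$. Therefore
\[
D'-D=\sum_v(\pi'_v-\pi_v)+|I|(\vartheta'-\vartheta)+o(r).
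\]
By the definition of a sample, $D'-D=\sum_v(\pi'_v-\pi_v)+o(r)$. Hence $\vartheta'-\vartheta=o(r/n)$, and so $N\subseteq N'$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:star}}

We treat $R=R^+$. For $R^-$, reverse the signs of $Y$ and of the tilts below. Put
\[
L'=\frac{r^2}{2\varsigma^2}\ge(1-o(1))L,\qquad Y=\frac{\E|R|-|R|}r .
\]
Give $R$ the label $j\in\{1,\dots,J-1\}$ if $g_j\le Y<g_{j+1}$, and the label $0$ otherwise. Let $w_j$ be the probability of label $j$. Since $r\ll D$, Bernstein's inequality gives
\begin{equation}\label{eq:labels}
w_j\le e^{-(g_j^2-o(1))L'},\qquad\Pr(|Y|\ge\alpha)\le e^{-(\alpha^2-o(1))L'} .
\end{equation}
Conditioned on a size with $|Y|<\alpha$, the set $R$ is a sample with profile $\pi_v+(\rho_v-Y+o(1))r/|I|$.

Let $\nu$ be the law of $N$. For $j\ge1$, let $\nu_j$ be its tilt by $-\psi^jr/\varsigma^2$, and let $Z_j=d\nu_j/d\nu$. Define $\nu_0$ to be the probability measure proportional to $(1-\Phi)\nu$, where
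\[
\Phi=\sum_{j\ge1}\min\{w_jZ_j,\ 1/\log n\}.
\]
Replacing one element of $N$ changes each $Z_j$ by a factor $1+O(r/D)$. It therefore changes $1-\Phi$ by a factor $1+o(r/D)$. Thus $\nu_0$ is the law of a $(\pi,o(r/D))$-sample.

By \eqref{eq:tilt}, each $\nu_j$, including $\nu_0$, has profile $\pi_v-(\psi^j_v+o(1))r/|I|$. If $R$ has label $j$ and $|Y|<\alpha$, then $\rho_v+\psi_v^j-Y\ge\delta$ for all $v$. Apply Lemma~\ref{l:compare} for each such size of $R$. We obtain a set with law $\nu^*=\sum_{j\ge0}w_j\nu_j$ that is w.v.h.p.\ contained in $R$, unless $|Y|\ge\alpha$.

It remains to bound the total variation distance between $\nu^*$ and $\nu$. Since $\E_\nu(1-\Phi)\ge w_0$, we have $w_0\nu_0\le(1-\Phi)\nu$. So the distance is at most
\[
\sum_{j\ge1}\E_\nu\max\{0,\ w_jZ_j-1/\log n\}\le\sum_{j\ge1}(\log n)^{m_j-1}\E_\nu(w_jZ_j)^{m_j},
\]
where $m_j=\alpha/a_j\ge1$ is a constant. By \eqref{eq:mgf} and \eqref{eq:labels},
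\[
\log\E_\nu(w_jZ_j)^{m_j}\le\bigl(-m_jg_j^2+(m_j^2-m_j)a_j^2+o(1)\bigr)L'=-(\alpha^2-o(1))L',
\]
where we used $g_j^2=2\alpha a_j-a_j^2$. This proves the lemma.\qed

\section{Switchings}\label{s:switch}

\subsection{Proof of Lemma~\ref{l:nbhd}}

Fix $u$. Given a factor $B$, put $A=S-B$ and consider both graphs on $V\setminus\{u\}$. Give an edge $e\in A$ the mass $\pi_e$, and an edge $e\in B$ the mass $1-\pi_e$. Let $m_A(w)$ and $m_B(w)$ be the total masses at $w$. Both are $\Theta(D)$. The masses are chosen so that, for every factor,
\begin{equation}\label{eq:balance}
m_A(w)-m_B(w)=\sum_{v\in S(w)}\pi_{vw}-D_w+O(1)=O(\gamma D).
\end{equation}
Let $P_A$ and $P_B$ be the transition matrices of the random walks that choose edges in proportion to mass. Put $Q=P_AP_B$ and $\hat m=m_A/\sum_wm_A(w)$.

The nonzero entries of $P_A$ are $\Theta(1/n)$ and those of $P_B$ are $\Theta(1/D)$. The column sums of $P_B$ are $\Theta(1)$, so all entries of $Q$ are $O(1/n)$. Since $m_AP_A=m_A$ and $m_BP_B=m_B$, \eqref{eq:balance} gives $\hat mQ=(1+O(\gamma))\hat m$ entrywise.

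Suppose that $B$ is mixing, even with $21$ in place of $20$. Then all entries of $P_AP_BP_A$, and hence of $Q^2$, are $\Omega(1/n)$. So $Q^2$ contracts the $\ell_1$-distance between probability vectors by a constant factor. Let $\ell=\lceil C\log D\rceil$ for a large constant $C$. Every row of $Q^{\ell-1}$ is within $\ell_1$-distance $O(\gamma)$ of $\hat m$, and one more step gives
\[
Q^\ell(a,b)=(1+O(\gamma))\hat m(b).
\]

Let $a\ne b$, and let $w_0=a,w_1,\dots,w_{2\ell}$ be the walk that alternates between $P_A$ and $P_B$. For $i<j$, the probability that $w_i=w_j$ and $w_{2\ell}=b$ is $O(1/(Dn))$. If $j\le2\ell-2$, step $j$ costs $O(1/D)$ and the last two steps cost $O(1/n)$. If $j=2\ell-1$, the last two steps cost $O(1/n)$ and $O(1/D)$. If $j=2\ell$, step $i$ must reach $b$, at cost $O(1/D)$, and the last two steps cost $O(1/n)$.

For an alternating path $\mathbf w$ of length $2\ell$ from $a$ to $b$, let $f(B,\mathbf w)$ be its probability divided by $\hat m(b)$. As $\ell^2/D=O(\gamma)$, we have shown that
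\begin{equation}\label{eq:flow}
\sum_{\mathbf w}f(B,\mathbf w)=1+O(\gamma).
\end{equation}
Explicitly,
\[
f(B,\mathbf w)=\frac{\bigl(\sum_wm_A(w)\bigr)\prod_{e\in\mathbf w\cap A}\pi_e\prod_{e\in\mathbf w\cap B}(1-\pi_e)}{\prod_{i\text{ even}}m_A(w_i)\prod_{i\text{ odd}}m_B(w_i)},
\]
where $0\le i\le2\ell$.

Now let $B(u)=U\cup\{a\}$, where $a,b\in S(u)\setminus U$. Exchange edges and non-edges along $\mathbf w$, and replace $ua$ by $ub$. This gives a factor $B'$ with $B'(u)=U\cup\{b\}$. The reversed path $\mathbf w'$ is alternating for $B'$, and $(B',\mathbf w')$ determines $(B,\mathbf w)$. The totals $m_A,m_B$ change by $O(1)$, and only on the path. The odds $y_vy_w$ telescope along the path, so
\[
f(B,\mathbf w)=(1+O(\ell/D))\frac{y_a}{y_b}f(B',\mathbf w').
\]
If $B$ is mixing, then $B'$ is mixing with $21$ in place of $20$. Summing and applying \eqref{eq:flow} on both sides gives
\begin{equation}\label{eq:swap}
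\Pr\bigl(B(u)=U\cup\{a\},\ B\text{ is mixing}\bigr)\le(1+O(\gamma))\frac{y_a}{y_b}\Pr\bigl(B(u)=U\cup\{b\}\bigr).
\end{equation}

The most likely value of $B(u)$ has probability at least $2^{-n}$. Every other subset of $S(u)$ of size $D_u$ is reached from it by at most $n$ replacements. While the probability is at least $4^{-n}$, \eqref{eq:swap} and admissibility show that a replacement loses at most a factor $2$. So all these sets have probability at least $4^{-n}$. Since $4^ne^{-2n}=O(\gamma)$, we may drop the mixing event from \eqref{eq:swap}. This proves the lemma.\qed

\subsection{Proof of Lemma~\ref{l:cover}}

Give the edges of $S-B$ independent uniform labels in $[0,1]$. Let $A_\tau$ consist of those with label at most $\tau$, and put $F_\tau=B\cup A_\tau$ and $h=\tau n$. Let $\tau$ decrease from $1$ to
\[
q_0=q\exp\bigl(-\sqrt{D/(qn)}\bigr)\sim q .
\]
Throughout, $h\ge L$ and $h^2=\Omega(dL)$. Given the graphs observed so far, $B$ is a uniform factor of $F_\tau$.

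For some constant $c>0$, all the graphs $A_\tau$ have minimum degree at least $ch$. By Chernoff's bound this holds w.v.h.p.\ in the first case of the lemma, and a.a.s.\ in the second. The degrees of $A_\tau$ are determined by $F_\tau$. We prove that w.v.h.p., whenever $A_\tau$ has minimum degree at least $ch$,
\begin{equation}\label{eq:crude}
\Pr(e\in B\mid F_\tau)\le C_1D/h\qquad\text{for all }e\in F_\tau .
\end{equation}

This implies the lemma. In the time variable $-\log\tau$, an edge $e$ leaves $F_\tau$ at rate $1-\Pr(e\in B\mid F_\tau)$. Let $H$ start at $S$ and lose each edge at rate exactly $1-C_1D/h$. While \eqref{eq:crude} holds, thinning allows us to keep $H\supseteq F_\tau$. At the end, $H$ contains each edge of $S$ independently, with probability at most $q_0e^{C_1D/(q_0n)}\le q$.

It is enough to prove \eqref{eq:crude} for a fixed pair $e=uv$ and a fixed grid point $\tau$. For a large constant $C_0$, put
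\[
k=\lceil e^{-C_0}L/4\rceil,\qquad \ell=\lceil C_0^{-1}\log(1/\lambda)\rceil+5,\qquad \Sigma=\sum_wD_w\sim Dn .
\]
Implicit constants do not depend on $C_0$ unless we say so.

\paragraph{An overlap estimate.}
Fix $B$ and $m\in\{\ell-1,\ell\}$. Choose independent oriented edges $(a_i,b_i)$ of $B$, for $0\le i\le m$. The first and last have arbitrary laws, and the others are uniform. Call the $m$ pairs $b_{i-1}a_i$ the \emph{links}.

Let $\mathcal J$ be a union of at most $j\le k$ matchings, each of size at most $\ell$, and put $\zeta=2j/h\le e^{-C_0}$. Suppose that each of $b_0$ and $a_m$ is covered by $\mathcal J$ with probability at most $\beta\le1$. If $Z$ counts the links in $\mathcal J$, then
\begin{equation}\label{eq:overlap}
\E(1+1/\tau)^Z-1=O\bigl(\beta\zeta+\ell^2\zeta/n+\zeta^3d/h\bigr).
\end{equation}

To prove this, expand the left side as $\sum_R\tau^{-|R|}\Pr(\text{all links indexed by $R$ are in }\mathcal J)$, over nonempty $R\subseteq[m]$. Different maximal runs of consecutive indices in $R$ involve different chosen edges, so they are independent. An end of a uniform edge equals a given vertex with probability at most $2/n$. Expose each run in order, starting from edge $0$ or edge $m$ if it involves one of them.

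A run of length $i$ that involves exactly one of these two edges contributes at most $\beta\zeta^i$. A run that involves neither contributes at most $(4\ell/n)\zeta^i$, as its first link lies in $\mathcal J$ with probability at most $8j\ell/n^2$. For $R=[m]$, ignore the last link. The contribution is at most $\zeta^{\ell-2}/\tau\le\zeta^3\lambda n/h$. The total is at most
\[
(1+2\beta\zeta)^2(1+8\ell\zeta/n)^\ell-1+\zeta^3\lambda n/h,
\]
which gives \eqref{eq:overlap}.

\paragraph{Forward switchings.}
Let $X$ count the paths of length $2\ell+1$ from $u$ to $v$ that alternate between $A_\tau$ and $B$ and begin in $A_\tau$. Condition on a mixing factor $B\ni uv$. Condition also on the sets $A_\tau(u)$ and $A_\tau(v)$, assumed to have size at least $ch$, and choose a subset of size $\lceil ch\rceil$ in each.

Take $m=\ell-1$. Choose the first edge uniformly subject to $a_0$ lying in the first subset, and the last subject to $b_m$ lying in the second. There are $\Theta(h^2D^2\Sigma^{\ell-2})$ possible sequences. Each end of the first or last edge equals a given vertex with probability $O(1/h)$. So the vertices of the sequence are distinct and avoid $u,v$ with probability $1-o(1)$.

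All links lie in $S-B$ with probability $\Omega(1)$. Indeed, choose the first and last edges, and then the others from left to right. Each new link is in $S-B$ with probability at least $1-(1+o(1))(\Delta+1)/n\ge e^{-3\lambda}$, and $\lambda\ell=O(1)$. The final choice creates two links, and by mixing both are in $S-B$ with probability at least $1/21$.

Among the sequences with both properties, the expected number whose links all lie in $A_\tau$ is therefore
\[
\mu=\Theta(\tau^{\ell-1}h^2D^2\Sigma^{\ell-2}).
\]
Each of these gives a path counted by $X$. Janson's inequality~\cite[Theorem~2.14]{JLR} yields $\Pr(X\le\mu/2)\le\exp(-\mu^2/8\bar\Delta)$. Here $\bar\Delta$ sums, over ordered pairs of such sequences sharing a link, the probability that both are present. Equal sequences are included. Applying \eqref{eq:overlap} with $j=1$ and $\beta=O(\ell/h)$ gives
\[
\bar\Delta/\mu^2=O\bigl(\ell/h^2+\ell^2/(nh)\bigr).
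\]
Since $h\ge L\ge\log n$, we conclude that $\Pr(X\le\mu/2)\le e^{-\Omega(C_0L)}$.

\paragraph{Inverse switchings.}
Let $Y$ count the alternating paths of length $2\ell+1$ from $u$ to $v$ that begin in $B$. Condition on any factor $B$. Take $m=\ell$, with the first edge uniform subject to $a_0=u$ and the last uniform subject to $b_m=v$.

To bound $\E Y^k$, choose $k$ paths one at a time. At each step apply \eqref{eq:overlap} with $j=k$, $\beta=1$, and $\mathcal J$ the union of the earlier links. Its right side is $O(1)$, because $\zeta d/h=O(dL/h^2)=O(1)$. Hence $\E Y^k\le(O(\mu'))^k$, where $\mu'=\tau^\ell D^2\Sigma^{\ell-1}$. By Jensen's and Markov's inequalities, w.v.h.p.\ $\E(Y\mid F_\tau)\le C_2\mu'$, where $C_2$ may depend on $C_0$.

\paragraph{Double counting.}
Take $C_0$ large. By the forward estimate, admissibility and Markov's inequality, w.v.h.p.\ the following holds: if $A_\tau$ has minimum degree at least $ch$, then
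\[
\Pr(uv\in B,\ X\le\mu/2\mid F_\tau)\le n^{-2}.
\]
Let $uv\in F_\tau$. Switching along the cycle formed by $uv$ and an alternating path shows that
\[
\E\bigl(X\one\{uv\in B\}\mid F_\tau\bigr)=\E\bigl(Y\one\{uv\notin B\}\mid F_\tau\bigr).
\]
Consequently $\Pr(uv\in B\mid F_\tau)\le n^{-2}+2C_2\mu'/\mu$. Since $\mu'/\mu=O(\tau\Sigma/h^2)=O(D/h)$, this proves \eqref{eq:crude} and the lemma.\qed

\end{document}
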